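\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\AVR}{\operatorname{AVR}}

\begin{document}
\title[Ricci pinched manifolds]{The regularity and rigidity of non-collapsed Ricci pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a complete manifold with $Rc\geq \epsilon Rg\geq 0$, we prove the Hamilton--Ni pinching conjecture when the asymptotic volume ratio exceeds a dimensional constant $v_n<1$. Nothing is assumed about the full curvature tensor. In dimension four we prove it for volume ratio above $\frac12$, and above $\frac14$ for spin manifolds. The main new point is that pinching turns a splitting map into a chart with H\"older estimates. As a consequence, the codimension four theorem and the finiteness theorem of Cheeger and Naber hold under a lower bound for $Rc-\epsilon Rg$, without any upper curvature bound.
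\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a complete three-manifold satisfying
\begin{equation}\label{pinch}
Rc\geq \epsilon Rg\geq 0
\end{equation}
with a constant $\epsilon>0$, Hamilton conjectured that the manifold is compact or flat \cite[Conjecture 3.39]{CLN}. After the work of Chen and Zhu \cite{CZ}, this was proved by Lott \cite{Lott}, Deruelle, Schulze and Simon \cite{DSS1}, and Lee and Topping \cite{LT}. For other approaches, see \cite{HK} and \cite{CXZ}. Ni asked the corresponding question in every dimension $n\geq 3$ (see \cite{Ni}). In the form stated in \cite[Conjecture 1.1]{DJ}, the \textbf{Hamilton--Ni conjecture} says that a complete manifold satisfying (\ref{pinch}) is compact or Ricci-flat.

Later work in higher dimensions uses additional structure. Under the stronger PIC1 pinching, the conclusion was proved in \cite{DSS2} for Euclidean volume growth and in \cite{DLSST} in general. Deng and Ji \cite{DJ} proved the K\"ahler case (also see \cite{LN}). Under (\ref{pinch}) alone there are two obstacles, which are pointed out in \cite{DSS1} and \cite{DSS2}. The Ricci flow does not preserve (\ref{pinch}) when $n\geq 4$, and the asymptotic cones are not known to satisfy any equation. In this paper we remove the second obstacle, and no flow is needed.

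We fix $n\geq 3$ and $0<\epsilon<\frac1n$. For $\kappa\geq 0$, a metric is called \textbf{$(\epsilon,\kappa)$-pinched} if
\begin{equation}\label{pinch2}
S\geq \epsilon sg\geq 0,\qquad \text{where}\quad S=Rc+\kappa g,\quad s=\tr_gS .
\end{equation}
This is equivalent to the one-sided bound $Rc-\epsilon Rg\geq -(1-n\epsilon)\kappa g$. It covers (\ref{pinch}), any lower bound of the Schouten tensor, and any two-sided bound of $Rc$. The \textbf{asymptotic volume ratio} is $\AVR=\lim_{r\to\infty}V(B_r(p))/(\omega_nr^n)$. We put $v_3=0$, and for $n\geq4$,
\[
v_n=\sup\Big\{\frac{V(Y^m)}{V(\mathbb S^m)}:\ 3\leq m\leq n-1,\ Y \text{ closed},\ Rc_Y=(m-1)g_Y,\ Y\neq \mathbb S^m\Big\},
\]
where $\mathbb S^m$ is the unit round sphere. Then $v_4=\frac12$, and $v_n<1$ by Anderson's gap theorem \cite{An}.

We prove the following results.
\begin{enumerate}
\item If (\ref{pinch}) holds and $\AVR>v_n$, then $M^n$ is isometric to $\R^n$. If only $\AVR>0$, every asymptotic cone is smooth and Ricci-flat away from a closed set of codimension at least four (Theorem \ref{thm gap}).
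\item If $n=4$, (\ref{pinch}) holds and $\AVR>0$, then $M$ is asymptotically locally Euclidean. It is flat if $\AVR>\frac12$ or if it is homeomorphic to $\R^4$. It is Ricci-flat if it is spin and $\AVR>\frac14$ (Theorem \ref{thm four}).
\item Non-collapsed limits of $(\epsilon,\kappa)$-pinched manifolds have singular sets of codimension at least four (Theorem \ref{thm codim}). Closed $(\epsilon,\kappa)$-pinched four-manifolds with volume bounded below and diameter bounded above have finitely many diffeomorphism types (Theorem \ref{thm finite}).
\end{enumerate}
Thus the conjecture is settled for large volume growth, with a threshold independent of $\epsilon$. This paper does not decide it outside the cases listed. To our knowledge, (1) was not known for any $n\geq4$, even with a threshold depending on $\epsilon$. The statements in (3) were proved by Cheeger and Naber \cite{CN} for bounded Ricci curvature. Both fail for $\epsilon=0$, by smoothed two-dimensional cones and by Perelman's examples \cite{Pe}.

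Our starting point is the work of Xu and Zhou \cite{XZ}, which makes part of the Cheeger--Colding theory \cite{CC96}, \cite{CC97} explicit. They replace a squared distance function by a model function $f$ with $\Delta f=2n$, apply the Bochner formula to $|\nabla f|^2-4f$, and obtain a splitting map from almost maximal volume. We recall from \cite{CN} that a harmonic map $\mathbf b:B_r(p)\to\R^k$ is a \textbf{$\delta$-splitting map} if
\[
|\nabla \mathbf b|\leq 1+\delta,\qquad \fint_{B_r(p)}|\langle\nabla \mathbf b_i,\nabla \mathbf b_j\rangle-\delta_{ij}|^2\leq\delta^2,\qquad r^2\fint_{B_r(p)}|\nabla^2\mathbf b_i|^2\leq\delta^2 .
\]
In \cite[Proposition 2.8]{XZ} the term $Rc(\nabla f,\nabla f)$ is dropped because of its sign. We keep it, since under pinching it controls the whole Ricci tensor wherever $\nabla f$ does not degenerate.

The technical difficulty is that the curvature could concentrate exactly where such gradients degenerate. We exclude this in Section \ref{sec chart}. In harmonic coordinates the Bianchi identity is an exact conservation law, which is the pseudotensor identity of Landau and Lifshitz \cite{LL}. Combined with pinching, it makes $r^{2-n}\int_{B_r}s$ decay like a power of $r$. This gives a H\"older estimate of the metric, and Anderson's point-picking argument \cite{An} then applies. Inside a fixed conformal class, related H\"older estimates are known from the $\sigma_k$-Yamabe problem with $k>\frac n2$ (see \cite{GV}).

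In Section \ref{sec cone} we use model functions to show that limit cones are Ricci-flat, and we follow the slicing argument of \cite{CN} to exclude singularities of codimension two. Section \ref{sec four} treats dimension four. There we adapt the bubble analysis of \cite{AC} and \cite{CN}, the three circles method of \cite{Ding} and \cite{Xu}, and the spinor argument of Witten \cite{Wi} and Nakajima \cite{Na}.

\section{H\"older estimate of splitting maps}\label{sec chart}

\subsection{The conservation law in harmonic coordinates}

In this subsection and the next, $g$ is a smooth $(\epsilon,\kappa)$-pinched metric on the Euclidean ball $\mathbb B_1\subset\R^n$, and the coordinate functions are $g$-harmonic. We write
\[
G=(g^{ij}),\qquad A=\sqrt{\det g}\;G,\qquad \eta=\sup_{\mathbb B_1}|G-I|\leq 10^{-2}.
\]
Integrals are taken with respect to the Lebesgue measure. We have $\partial_jA^{ij}=0$ and $\Delta=g^{kl}\partial_k\partial_l$. The Bochner formula gives
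\begin{equation}\label{bochner}
\Delta g^{ij}=2Rc^{ij}+2\langle\nabla^2x^i,\nabla^2x^j\rangle .
\end{equation}
The components of $-\nabla^2x^i$ are the Christoffel symbols, so $\sum_i|\nabla^2x^i|^2$ is comparable to $|\partial g|^2$. In particular
\begin{equation}\label{system}
\partial_k(A^{kl}\partial_lG)=F,\qquad |F|\leq C(n)(|\partial g|^2+s+\kappa).
\end{equation}

\begin{lemma}\label{lem conservation}
There is a smooth matrix field $T$ with $\partial_jT^{ij}=0$ such that, for every Euclidean unit vector $\nu$,
\[
\tr T\geq (n-2)s-E,\qquad T(\nu,\nu)\leq(1-2\epsilon)s+E,
\]
where $E=C(n)(|\partial g|^2+\eta s+\kappa)$.
\end{lemma}

\begin{proof}
Define $T^{ij}=\partial_k\partial_l(A^{ik}A^{jl}-A^{ij}A^{kl})$. The bracket is antisymmetric in $j,k$, so $\partial_jT^{ij}=0$. From $\partial_jA^{ij}=0$ we get
\[
T^{ij}=\partial_lA^{ik}\,\partial_kA^{jl}-\sqrt{\det g}\;\Delta A^{ij}.
\]
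Regard $A$ as a function of $G$. By the chain rule,
\[
\Delta A^{ij}=\sqrt{\det g}\,\big(\Delta g^{ij}-\tfrac12g^{ij}g_{kl}\Delta g^{kl}\big)+O(|\partial g|^2).
\]
Hence (\ref{bochner}) and $|S|\leq s$ yield
\[
T^{ij}=\det g\,(Rg^{ij}-2Rc^{ij})+O(|\partial g|^2)=s\delta_{ij}-2S_{ij}+O(|\partial g|^2+\eta s+\kappa).
\]
Now use $\sum_iS_{ii}=s+O(\eta s)$ and $S(\nu,\nu)\geq\epsilon s-O(\eta s)$.
\end{proof}

\subsection{The decay of the curvature integral}

\begin{prop}\label{prop holder}
There are $\eta_0,\alpha\in(0,10^{-2}]$ and $C$, depending only on $n,\epsilon$, with the following property. If $\eta\leq\eta_0$ and $\kappa\leq1$, then
\[
\|G-I\|_{C^\alpha(\mathbb B_{1/2})}+\|\partial g\|_{L^2(\mathbb B_{1/2})}+\|s\|_{L^1(\mathbb B_{1/2})}\leq C(\eta+\kappa).
\]
\end{prop}

\begin{proof}
For balls with a fixed center, put
\[
P(r)=r^{2-n}\int_{\mathbb B_r}s,\qquad D(r)=r^{2-n}\int_{\mathbb B_r}|\partial G|^2 .
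\]

\textbf{Step (1)}. Let $0<\lambda<\frac12$, $q=\frac{n-2}{1-2\epsilon}\in(n-2,n)$, and $\zeta(t)=\min\{\lambda^{-q},t^{-q}\}-1$. Test $\partial_jT^{ij}=0$ with the Lipschitz field $\zeta(|x|)x$, which vanishes on $\partial\mathbb B_1$. Since $\zeta\geq0\geq\zeta'$, Lemma \ref{lem conservation} with $\nu=x/|x|$ gives
\begin{align*}
0&=\int_{\mathbb B_1}\zeta\tr T+|x|\zeta'\,T(\nu,\nu)\\
&\geq\int_{\mathbb B_1}s\big[(n-2)\zeta+(1-2\epsilon)|x|\zeta'\big]-(1+n)\lambda^{-q}\int_{\mathbb B_1}E .
\end{align*}
The square bracket equals $(n-2)(\lambda^{-q}-1)$ on $\mathbb B_\lambda$ and $-(n-2)$ outside $\mathbb B_\lambda$. With $\sigma=q-(n-2)>0$, we obtain
\begin{equation}\label{decay P}
P(\lambda)\leq\lambda^\sigma P(1)+C_1\lambda^{2-n}\big(D(1)+\eta P(1)+\kappa\big).
\end{equation}
Here and below $C_1=C_1(n)\geq1$.

\textbf{Step (2)}. Let $H$ be the Euclidean harmonic extension of $G|_{\partial\mathbb B_1}$. (We only apply this step on interior balls, where $g$ is smooth up to the boundary.) Then $|G-H|\leq2\eta$, and both $H$ and $G-H$ have energy at most $D(1)$. Testing (\ref{system}) with $G-H$, we get
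\[
\int_{\mathbb B_1}|\partial(G-H)|^2=\int_{\mathbb B_1}\partial G\cdot\partial(G-H)\leq C(n)\eta\big(D(1)+P(1)+\kappa\big).
\]
Since $\int_{\mathbb B_\lambda}|\partial H|^2\leq\lambda^nD(1)$, it follows that
\begin{equation}\label{decay D}
D(\lambda)\leq C_1\lambda^2D(1)+C_1\lambda^{2-n}\eta\big(D(1)+P(1)+\kappa\big).
\end{equation}

Choose $\lambda\leq 2^{-50}$ with $\lambda^\sigma\leq\frac14$ and $C_1\lambda^2\leq\frac18$, and define $\alpha$ by $\lambda^{2\alpha}=\frac12$. Put
\[
m(r)=P(r)+8C_1\lambda^{2-n}\big(D(r)+\kappa r^2\big).
\]
If $\eta_0$ is small in terms of $\lambda$ and $n$, the rescaled forms of (\ref{decay P}) and (\ref{decay D}) give
\begin{equation}\label{decay m}
m(\lambda r)\leq\tfrac12m(r)
\end{equation}
for every center in $\mathbb B_{1/2}$ and every $r\leq\frac14$.

\textbf{Step (3)}. By (\ref{bochner}), we have $\Delta(\tr G-n)\geq c(n)(|\partial g|^2+s)-C(n)\kappa$. Multiply by $\phi\sqrt{\det g}$, where $\phi$ is a Euclidean cut-off function, and integrate by parts twice. Since $\Delta\phi=g^{kl}\partial_k\partial_l\phi$ is bounded, we get
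\[
\int_{\mathbb B_{7/8}}(|\partial g|^2+s)\leq C(\eta+\kappa).
\]
So (\ref{decay m}) implies $m(r)\leq C(\eta+\kappa)r^{2\alpha}$ for $r\leq\frac14$.

Testing (\ref{system}) with $\phi^2(G-I)$, where $\phi$ is now supported in $\mathbb B_{7/8}$, gives $\int_{\mathbb B_{3/4}}|\partial G|^2\leq C(\eta+\kappa)^2$. Also (\ref{decay D}) becomes
\[
D(\lambda r)\leq\tfrac18D(r)+C(\eta+\kappa)^2r^{2\alpha}.
\]
By iteration, $D(r)\leq C(\eta+\kappa)^2r^{2\alpha}$. Morrey's Dirichlet growth theorem completes the proof.
\end{proof}

\subsection{The splitting map is a chart}

From now on, manifolds are complete and connected. We recall the following result of Cheeger and Colding (\cite{Co}, \cite{CC96}, \cite{CC97}; also see \cite{CN}). For $Rc\geq0$, an explicit construction of the splitting map on a smaller ball is given in \cite[Theorem 4.9]{XZ}.

\begin{lemma}\label{lem splitting}
For each $\delta>0$ there is $\tau(n,\delta)>0$ such that, if $Rc\geq-\tau g$ and $V(B_8(x))\geq(1-\tau)\omega_n8^n$, then there is a $\delta$-splitting map $\mathbf b:B_4(x)\to\R^n$ with $\big||\mathbf b(y)-\mathbf b(z)|-d(y,z)\big|\leq\delta$ for all $y,z\in B_4(x)$.
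\end{lemma}

\begin{definition}
The \textbf{chart radius} $r_x$ is the supremum of the numbers $r$ for which there is a harmonic map $u:B_r(x)\to\R^n$ satisfying, on $B_r(x)$,
\[
\big|(\langle\nabla u_i,\nabla u_j\rangle)-I\big|\leq\eta_0\qquad\text{and}\qquad |u(y)-u(z)|\geq\tfrac12d(y,z).
\]
\end{definition}

The function $r_x$ is positive, and it is $1$-Lipschitz unless it is identically infinite. The image of $u$ contains the Euclidean ball of radius $\frac r2$ about $u(x)$, so Proposition \ref{prop holder} applies there after scaling. By the Schauder estimate, bounded solutions of $\Delta f=\mathrm{const}$ have uniform interior $C^{2,\alpha}$ bounds in these charts.

\begin{theorem}\label{thm regularity}
There is $\delta=\delta(n,\epsilon)>0$ such that, if $M^n$ is $(\epsilon,\kappa)$-pinched, $\kappa r^2\leq\delta$ and $V(B_r(x))\geq(1-\delta)\omega_nr^n$, then $r_x\geq\delta r$.
\end{theorem}

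\begin{proof}
Otherwise there are counterexamples $(M_i,x_i)$ with $r=1$ and $\delta_i\to0$. Let $y_i$ minimize $r_y/(\sqrt{\delta_i}-d(y,x_i))$ on $B_{\sqrt{\delta_i}}(x_i)$. The minimum is less than $\sqrt{\delta_i}$. Rescale so that $r_{y_i}=1$. For large $i$ we then have $r_y\geq\frac12$ on $B_8(y_i)$. Moreover $\kappa_i\to0$, and $V(B_8(y_i))\to\omega_n8^n$ by the Bishop--Gromov theorem. Let $\mathbf b^{(i)}:B_4(y_i)\to\R^n$ be given by Lemma \ref{lem splitting}, with errors tending to zero.

By the estimates in the charts, the Gram matrices of $\nabla\mathbf b^{(i)}$ are uniformly H\"older on $B_3(y_i)$. They tend to $I$ in mean square, hence uniformly on $B_2(y_i)$.

Let $y,z\in B_2(y_i)$, and let $u$ be a chart of radius $\frac14$ at $y$. The map $\mathbf b^{(i)}\circ u^{-1}$ has bounded second derivatives near $u(y)$, and its differential at $u(y)$ has singular values at least $\frac9{10}$. So there is $c(n,\epsilon)>0$ such that $d(y,z)\leq c$ implies
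\[
|\mathbf b^{(i)}(y)-\mathbf b^{(i)}(z)|\geq\tfrac34|u(y)-u(z)|\geq\tfrac12d(y,z).
\]
For the last inequality we pull back the straight segment by $u$. If $d(y,z)>c$, the lower bound $\frac12d(y,z)$ follows from Lemma \ref{lem splitting} for large $i$. Thus $r_{y_i}\geq2$, which is a contradiction.
\end{proof}

\section{The limit cones are Ricci-flat}\label{sec cone}

A \textbf{pinched limit} is a pointed Gromov--Hausdorff limit $(X,p)$ of $(\epsilon,\kappa_i)$-pinched manifolds $(M_i^n,p_i)$ with $\kappa_i$ bounded and $\inf_iV(B_1(p_i))>0$. It is a \textbf{pinched cone} if $\kappa_i\to0$ and $X$ is a metric cone with vertex $p$.

We use the following facts about non-collapsed Ricci limits from \cite{Co}, \cite{CC96} and \cite{CC97}.
\begin{itemize}
\item Volume converges. Tangent cones are metric cones. If $\kappa_i\to0$, a limit with constant volume ratio at a point is a metric cone at that point.
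\item A cone which splits off $\R^{n-1}$ is $\R^n$.
\item The set of points where no tangent cone splits off $\R^{k+1}$ has Hausdorff dimension at most $k$.
\end{itemize}
By a diagonal argument, tangent cones of pinched limits are pinched cones. So are asymptotic cones, when $\kappa_i\to0$ and the volume growth is Euclidean. The \textbf{density} at $x$ is the limit of the volume ratio of $B_r(x)$ as $r\to0$. The regular set $\mathcal R$ is the set of points of density $1$, which are the points with tangent cone $\R^n$.

\subsection{The Ricci term of model functions}

\begin{lemma}\label{lem convergence}
Let $X$ be a pinched limit and $x_i\to x\in X$. If $x\in\mathcal R$, then $\liminf r_{x_i}>0$. Otherwise $r_{x_i}\to0$. The set $\mathcal R$ is open and is a manifold with a $C^\alpha$ Riemannian metric.
\end{lemma}

\begin{proof}
The first claim follows from volume convergence and Theorem \ref{thm regularity}. Suppose $r_{x_i}$ is bounded below along a subsequence. By Proposition \ref{prop holder}, the charts subconverge to a chart around $x$, and the metrics converge uniformly to a $C^\alpha$ metric. All points of this chart are regular. The transition maps are harmonic, so they subconverge in $C^2$. This proves the remaining claims.
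\end{proof}

As usual, after passing to a subsequence we patch these charts to embed compact subsets of $\mathcal R$ into $M_i$. Convergence in $C^1$ refers to these embeddings.

\begin{prop}\label{prop Ricci flat}
Let $X$ be a pinched limit with $\kappa_i\to0$, and let $c\in\{0,2\}$. Assume that near $x\in\mathcal R$ there is a Lipschitz weak solution of $\Delta w=nc$ such that $|\nabla w|^2-2cw$ is constant and $\nabla w(x)\neq0$. Then $X$ is smooth and Ricci-flat near $x$. In particular, the regular set of a pinched cone is smooth and Ricci-flat.
\end{prop}

\begin{proof}
\textbf{Step (1)}. We work on a small coordinate ball, where $w$ is $C^1$ and $|\nabla w|$ is bounded below. Let $f_i$ be the model function with $\Delta_{g_i}f_i=nc$ and boundary value $w$. The coefficients converge uniformly, so $f_i\to w$ in $W^{1,2}$, and then in $C^1_{loc}$ by the Schauder estimate. The Bochner formula gives
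\[
\tfrac12\Delta_{g_i}\big(|\nabla f_i|^2-2cf_i\big)=|\nabla^2f_i-cg_i|^2+Rc(\nabla f_i,\nabla f_i)\geq(\epsilon s_i-\kappa_i)|\nabla f_i|^2 .
\]
Integrate against a Euclidean cut-off function $\phi\geq0$. The function $|\nabla f_i|^2-2cf_i$ converges locally uniformly to a constant, and $\Delta_{g_i}\phi$ is bounded. So the integral of the left side tends to zero, and $s_i\to0$ in $L^1_{loc}$.

\textbf{Step (2)}. By Proposition \ref{prop holder}, $G_i\to G$ uniformly and weakly in $W^{1,2}$, and the terms $F_i$ in (\ref{system}) are bounded in $L^1$. Testing (\ref{system}) with $\phi(G_i-G)$ gives
\[
\int\phi\,A_i^{kl}\,\partial_lG_i\cdot\partial_k(G_i-G)\to0 .
\]
Hence $G_i\to G$ strongly in $W^{1,2}_{loc}$. By Step (1), the limit of (\ref{bochner}) is
\[
\Delta g^{kl}=2\langle\nabla^2x^k,\nabla^2x^l\rangle
\]
in the weak sense. This is an elliptic system with quadratic growth in the gradient, and its continuous $W^{1,2}$ solutions are smooth \cite[Chapter VI]{Gi}. The coordinates remain harmonic in the limit, so (\ref{bochner}) now shows that $Rc=0$.

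On a cone, let $w$ be the squared distance to the vertex. Then $|\nabla w|^2=4w$, and $\Delta w=2n$ by the homogeneity of the volume measure. This covers every regular point other than the vertex. If the vertex is regular, the cone is $\R^n$.
\end{proof}

\subsection{The absence of singularities in codimension two}

We recall the Slicing Theorem of Cheeger and Naber \cite{CN}, which needs only a lower Ricci bound.

\begin{lemma}\label{lem slicing}
For each $\theta>0$ there is $\delta(n,\theta)>0$ with the following property. Assume $Rc\geq-\delta g$, and let $u:B_2(p)\to\R^{n-2}$ be a $\delta$-splitting map with $u(p)=0$. Then, for all $z\in\mathbb B_1\subset\R^{n-2}$ outside a set of measure at most $\theta$, every $x\in u^{-1}(z)\cap B_1(p)$ and every $r\leq c(n)$, there is $L\in GL(n-2)$ such that $Lu$ is a $\theta$-splitting map on $B_r(x)$.
\end{lemma}

\begin{prop}\label{prop codim two}
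If $\R^{n-2}\times C(Y)$ is a pinched cone and $Y$ is a circle, then the cone is $\R^n$.
\end{prop}

\begin{proof}
\textbf{Step (1)}. Assume that the vertex $o$ of $C(Y)$ is singular. Choose splitting maps $u_i:B_2(p_i)\to\R^{n-2}$, with errors tending to zero, which converge to the projection. Choose $z_i\to0$ satisfying Lemma \ref{lem slicing} with $\theta_i\to0$, and put $\Sigma_i=u_i^{-1}(z_i)\cap\overline{B_{1/2}(p_i)}$.

On $\mathcal R$ the maps $u_i$ converge in $C^1$ to a submersion. So every point $(0,y)$ with $0<d(y,o)<\frac12$ is a limit of points of $\Sigma_i$, and hence so is $(0,o)$. Let $x_i$ minimize the chart radius on $\Sigma_i$, and let $r_i$ be the minimum. By Lemma \ref{lem convergence}, $r_i\to0$ and $x_i\to(0,o)$.

\textbf{Step (2)}. Rescale so that $r_i=1$, and take a limit $(X',x')$ of $(M_i,x_i)$. It has Euclidean volume growth. Apply Lemma \ref{lem slicing} on balls about $x_i$ whose rescaled radii tend to infinity slowly enough. We get maps $u_i'=L_i(u_i-z_i)$ which are $o(1)$-splitting on every fixed ball. By the almost splitting theorem, $X'=\R^{n-2}\times Z$ and $u_i'$ converges to the projection.

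The sets $\Sigma_i$ subconverge to a closed set $\Sigma\subset\{0\}\times Z$ containing $x'$. The chart radius is at least $1$ on $\Sigma_i$, so $\Sigma\subset\mathcal R$. Near $\Sigma$ the maps $u_i'$ converge in $C^1$ to a submersion, so $\Sigma$ is also open in $\{0\}\times Z$. Since $Z$ is connected, $\Sigma=\{0\}\times Z$. By translation, all points of $X'$ are regular.

Since $n\geq3$, we can apply Proposition \ref{prop Ricci flat} with $c=0$ to a coordinate of $\R^{n-2}$. Thus $X'$ is smooth and Ricci-flat. Then $Z$ is a complete flat surface with quadratic area growth, so $X'=\R^n$. By volume convergence and Theorem \ref{thm regularity}, we get $r_{x_i}\to\infty$. This contradicts $r_{x_i}=1$.
\end{proof}

\subsection{The codimension four theorem and the volume gap}

\begin{prop}\label{prop cones}
A pinched cone $X\neq\R^n$ does not split off $\R^{n-3}$, and the density at its vertex is at most $v_n$. If $n=4$, then $X=\R^4/\Gamma$, where $\Gamma\subset SO(4)$ is finite and acts freely on $\mathbb S^3$.
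\end{prop}

\begin{proof}
Among $X$ and its iterated tangent cones, choose a non-Euclidean one $X'=\R^k\times C(Y)$ with $k$ maximal. We know $k\leq n-2$. At a point outside $\R^k\times\{o\}$ every tangent cone splits off $\R^{k+1}$, so the point is regular. By Proposition \ref{prop Ricci flat}, $X'$ is smooth and Ricci-flat there. The coordinates of $\R^k$ and the squared radius are smooth by elliptic regularity. Hence $Y$ is a closed connected manifold of dimension $m=n-k-1$ with $Rc_Y=(m-1)g_Y$, and it is not the unit sphere.

Proposition \ref{prop codim two} excludes $m=1$. If $m=2$, then $Y=\R P^2$. But $\R^{n-3}\times C(\R P^2)$ is not a non-collapsed limit of manifolds with a lower Ricci bound, by a theorem of Bru\`e, Pigati and Semola \cite{BPS} (for bounded Ricci curvature, see \cite{CN}). So $m\geq3$ and $k\leq n-4$.

By the Bishop--Gromov theorem, the density at the vertex of $X$ is at most that of $X'$, which is $V(Y)/V(\mathbb S^m)\leq v_n$. If $n=4$, we can take $X'=X$, and the Einstein three-manifold $Y$ has constant curvature.
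\end{proof}

\begin{theorem}\label{thm codim}
A pinched limit is a $C^\alpha$ Riemannian manifold outside a closed set of Hausdorff dimension at most $n-4$. This set is empty for $n=3$ and discrete for $n=4$.
\end{theorem}

\begin{proof}
At a singular point no tangent cone is Euclidean. So Lemma \ref{lem convergence} and Proposition \ref{prop cones} give everything except discreteness. Let $n=4$, and suppose that singular points $x_j\neq x$ converge to $x$. After rescaling by $d(x_j,x)^{-1}$, they subconverge to a point of $\R^4/\Gamma$ other than the vertex. By volume convergence and Theorem \ref{thm regularity}, $x_j$ is regular for large $j$, a contradiction.
\end{proof}

\begin{theorem}\label{thm gap}
Let $(M^n,g)$, $n\geq3$, be complete with $Rc\geq\epsilon Rg\geq0$ for some $\epsilon>0$, and assume $\AVR>0$. Then every asymptotic cone of $M$ is smooth and Ricci-flat outside a closed set of Hausdorff dimension at most $n-4$. If $\AVR>v_n$, then $M$ is isometric to $\R^n$.
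\end{theorem}

\begin{proof}
An asymptotic cone is a pinched cone whose vertex has density $\AVR$. The first claim follows from Proposition \ref{prop Ricci flat} and Theorem \ref{thm codim}. If $\AVR>v_n$, the cone is $\R^n$ by Proposition \ref{prop cones}. Then $\AVR=1$, and we apply the equality case of the Bishop--Gromov theorem.
\end{proof}

\begin{remark}
The Eguchi--Hanson metric shows that $v_4=\frac12$ is optimal for flatness. Its products with $\R^{n-4}$ show that codimension four is optimal. For $n=2$ the pinching condition says nothing beyond $Rc\geq0$, and there is no gap.
\end{remark}

\section{The structure of pinched four-manifolds}\label{sec four}

We always assume $n=4$ in this section. By Proposition \ref{prop cones}, all densities have the form $\frac1N$ with $N\in\mathbb N$.

\subsection{The necks and the finiteness of diffeomorphism types}

We write $\Psi(\theta)$ for a quantity which tends to zero with $\theta$, when $\epsilon$ and $N$ are fixed.

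\begin{lemma}\label{lem neck}
Let $M^4$ be $(\epsilon,\kappa)$-pinched and $x\in M$. Assume that, for all $k$ in an interval of integers, $4^k\kappa\leq\theta_k$ and the rescaled ball $2^{-k}B_{2^{k+5}}(x)$ is pointed $\theta_k$-close to the ball about the vertex of a cone $\R^4/\Gamma_k$. Here $\Gamma_k$ acts freely on $\mathbb S^3$ and $|\Gamma_k|\leq N$.

If $\sup\theta_k$ is small, there is a smooth function $\rho$ on the union of the annuli $\{2^{k-1}<d(x,\cdot)<2^{k+1}\}$ such that, on the $k$th annulus, $2^{-k}\rho$ is $\Psi(\max_{|l-k|\leq1}\theta_l)$-close in $C^1$ to the radius of the cone and has uniform $C^2$ bounds in the charts. In particular, the region between two levels $\rho=2^k$ and $\rho=2^{l}$ is the product of a spherical space form and an interval.
\end{lemma}

\begin{proof}
By Lemma \ref{lem convergence}, we can embed the annulus $\{\frac18\leq|y|\leq8\}$ of the cone into $2^{-k}M$. On its image, solve $\Delta f_k=8$ with boundary value $4^k|y|^2$. As in Proposition \ref{prop Ricci flat}, $4^{-k}f_k$ is $\Psi(\theta_k)$-close to $|y|^2$ in $C^1$ in the interior.

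The difference $f_k-f_{k+1}$ is harmonic. It is small compared with $4^k$, since both functions are close to $d(x,\cdot)^2$. So it is also small in $C^1$ after rescaling. Define $\rho^2$ by interpolating from $f_k$ to $f_{k+1}$ in the region $\{2\leq4^{-k}f_k\leq3\}$, using a fixed cut-off function of $4^{-k}f_k$. Then $\rho$ has the stated properties and has no critical points.
\end{proof}

\begin{theorem}\label{thm finite}
For given $\epsilon,\kappa,v,D>0$, the closed $(\epsilon,\kappa)$-pinched four-manifolds with $V(M)\geq v$ and $\operatorname{diam}M\leq D$ have finitely many diffeomorphism types.
\end{theorem}

\begin{proof}
\textbf{Step (1)}. Let $M_i\to X$ be any pinched limit. A compact domain $\Omega\subset X$ whose boundary is a $C^1$ hypersurface of $\mathcal R$ determines domains $\Omega_i\subset M_i$. We prove the following by induction on $N$: if all densities in $\Omega$ are at least $\frac1N$, then infinitely many $\Omega_i$ are mutually diffeomorphic. The theorem follows by Gromov's compactness theorem, with $\Omega=X$.

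The case $N=1$ is Lemma \ref{lem convergence}. In general, $\Omega$ contains finitely many singular points. It suffices to find around each of them an arbitrarily small domain $U$, bounded by a spherical space form, such that the $U_i$ are mutually diffeomorphic along a subsequence. Indeed, $\Omega_i$ is then glued from fixed pieces along spherical space forms, and these have finite mapping class groups \cite{Mc}.

\textbf{Step (2)}. Let $x$ have density $\frac1{N'}$, where $2\leq N'\leq N$. Let $x_i$ minimize the chart radius on closed balls converging to a small ball about $x$ which contains no other singular point. Then $x_i\to x$. Let $\Theta_i(r)$ be the Bishop--Gromov ratio of $B_r(x_i)$. Fix $\Theta_*\in(\frac1{N'},\frac1{N'-1})$ and choose $t_i$ with $\Theta_i(t_i)=\Theta_*$. Then $t_i\to0$.

Suppose $r_i\to0$ and $r_i/t_i\to\infty$. In any limit of $(r_i^{-1}M_i,x_i)$, all balls about the base point have volume ratio in $[\frac1{N'},\Theta_*]$. The tangent cones at this point and the asymptotic cones are pinched cones, so their densities equal $\frac1{N'}$. Thus the ratio is constant, and the limit is a cone. Therefore Lemma \ref{lem neck} applies between the radii $Lt_i$ and $t$, for fixed large $L$, fixed small $t$ and all large $i$. Let $U_i$ and $U_i'$ be the domains about $x_i$ bounded by the outermost and the innermost dyadic level of $\rho$. They are diffeomorphic. Along a subsequence, their boundaries converge in $C^1$ at the scales $1$ and $t_i$ respectively.

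Let $(X',x')$ be a limit of $(t_i^{-1}M_i,x_i)$. As above, its asymptotic volume ratio is $\frac1{N'}$. If some $z\in X'$ had density $\frac1{N'}$, then $X'$ would be a pinched cone with vertex $z$. Since $B_1(x')$ has volume ratio $\Theta_*$, we would have $x'\neq z$. So $x'$ would be regular and $z$ singular, contrary to the choice of $x_i$ and Lemma \ref{lem convergence}. Hence all densities in $X'$ are at least $\frac1{N'-1}$. The induction hypothesis applies to the domains $U_i'$, and the proof is complete.
\end{proof}

\subsection{The harmonic coordinates at infinity}

Under pointwise curvature decay, coordinates at infinity were constructed in \cite{BKN}. In our setting the curvature need not even be bounded.

\begin{prop}\label{prop ALE}
Let $M^4$ satisfy (\ref{pinch}) and $0<\AVR<1$. Then there is $\Gamma\subset SO(4)$, acting freely on $\mathbb S^3$, with $|\Gamma|=\AVR^{-1}$, such that the complement of a compact set is diffeomorphic to $\{|x|>r_0\}/\Gamma$. In these coordinates,
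\begin{equation}\label{ALE}
|g_{ij}-\delta_{ij}|\leq C|x|^{-\frac52},\qquad \int_{r\leq|x|\leq2r}|\partial g|^2\leq Cr^{-3},\qquad\int_{r\leq|x|\leq2r}R\leq Cr^{-\frac12}.
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step (1)}. By Proposition \ref{prop cones}, Lemma \ref{lem neck} applies at all large scales, with $\theta_k\to0$. So the complement of a bounded set is a product $\{\rho\geq\rho_0\}$ over a spherical space form. Let $\mathcal E$ be its universal cover and $\Gamma\neq\{1\}$ the deck group. Blow-downs of $\mathcal E$ subconverge to $\R^4\setminus\{0\}$. Along them $\rho$ converges to $|x|$ in $C^1_{loc}$, and $\Gamma$ converges to a free orthogonal action.

We call a harmonic function $w$ on $\{\rho_0\leq\rho\leq r'\}\subset\mathcal E$ admissible if $w=0$ on $\partial\mathcal E$ and $\sum_{\gamma\in\Gamma}w\circ\gamma=0$. Then $N_w(r)=\max_{\rho=r}|w|$ is nondecreasing. A blow-down limit of uniformly bounded admissible functions extends harmonically across the origin, and it vanishes there.

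Suppose $w$ is harmonic on $\mathbb B_L\subset\R^4$, with $w(0)=0$, $N_w(1)=1$ and $|w|\leq L^{3/2}$. On $\mathbb B_1$ it differs from a linear function by at most $CL^{-1/2}|x|^2$. So for a fixed large $L$ we have $N_w(L^{-1})\geq2L^{-3/2}$. By compactness, there is $\rho_1$ such that, for $r\geq\rho_1$ and admissible $w$,
\begin{equation}\label{three circles}
N_w(Lr)\leq L^{\frac32}N_w(r)\quad\Longrightarrow\quad N_w(r)\leq L^{\frac32}N_w(r/L).
\end{equation}

Take a convergent blow-down sequence $r_j\to\infty$, and equivariant maps $\{\rho=r_j\}\to\mathbb S^3$ converging in $C^1$ to the identity. Use their components as outer boundary values of admissible functions. These span a four-dimensional $\Gamma$-invariant space $W_j$, and their blow-downs converge to the coordinate functions. So for large $j$, every $w\in W_j$ satisfies $N_w(r_j)\leq L^{3/2}N_w(r_j/L)$. Iterating (\ref{three circles}) inward, we get
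\begin{equation}\label{growth}
N_w(r')\leq C(r'/r)^{\frac32}N_w(r),\qquad\rho_1\leq r\leq r'\leq r_j .
\end{equation}
Choose bases of $W_j$ which are orthonormal in $L^2(\{\rho\leq2\rho_1\})$. By (\ref{growth}), they subconverge to a basis $u=(u_1,\dots,u_4)$ of a $\Gamma$-invariant space $W$ of admissible functions on $\mathcal E$. All $w\in W$ satisfy (\ref{growth}) for $\rho_1\leq r\leq r'$.

For each large $r$, take a basis of $W$ which is orthonormal for the averaged $L^2$ product on $\{\frac r2\leq\rho\leq2r\}$. By (\ref{growth}), any blow-down limit consists of four orthonormal harmonic functions on $\R^4$ which vanish at $0$ and grow at most like $|x|^{3/2}$. So they are linear. Thus, after a linear change depending on the scale, the blow-downs of $u$ subconverge in $C^1_{loc}$ to an orthogonal map.

\textbf{Step (2)}. By Step (1), $G=(\langle\nabla u_i,\nabla u_j\rangle)$ is positive definite for large $\rho$. Let $a_k$ be the diameter of $G(\{2^{k-1}\leq\rho\leq2^{k+1}\})$ in the $GL(4)$-invariant metric on positive matrices. It is unchanged by linear changes of $u$, so $a_k\to0$. Put $\beta_j=2^{\epsilon j}$ for $j\geq0$, and $\beta_j=2^{-5j/2}$ for $j<0$. We claim that there are $J$ and $k_0$ with
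\begin{equation}\label{annuli}
a_k\leq\tfrac12\max_{|j|\leq J}\beta_j^{-1}a_{k+j},\qquad k\geq k_0 .
\end{equation}

Otherwise there are $k_l\to\infty$ such that $a_{k_l+j}<2\beta_ja_{k_l}$ for $|j|\leq l$. Rescale by $2^{-k_l}$, and change $u$ linearly so that $G=I$ at one point of the unit level of $\rho$. By Step (1), $u$ is a harmonic chart on annuli exhausting $\R^4\setminus\{0\}$. The matrices $h_l=(G-I)/a_{k_l}$ are locally bounded. By Proposition \ref{prop holder}, a subsequence converges locally uniformly to a matrix field $h$ with
\[
|h|\leq C\big(|x|^{-\frac52}+|x|^\epsilon\big).
\]
By the definition of $a_{k_l}$, the field $h$ is not constant. The same proposition gives $|\partial g|^2/a_{k_l}\to0$ in $L^1_{loc}$. It also shows that $Rc/a_{k_l}$ subconverges to a matrix-valued measure $\mu$ with $\mu\geq\epsilon(\tr\mu)I\geq0$. The limits of (\ref{bochner}) and of $\partial_jA^{ij}=0$ are
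\begin{equation}\label{linear}
\Delta h=2\mu,\qquad\operatorname{div}\big(h-\tfrac12(\tr h)I\big)=0\qquad\text{on }\R^4\setminus\{0\}.
\end{equation}
So $T=(\tr\mu)I-2\mu$ is divergence free, and the mass of $\tr\mu$ on $\{r\leq|x|\leq2r\}$ is at most $C(r^{-1/2}+r^{2+\epsilon})$.

We test $T$ with $\zeta(|x|)x$, where $\zeta(t)=t(1+t)^{-3-2\epsilon}$. By the mass bound, the errors from cutting off near $0$ and $\infty$ tend to zero. With $\nu=x/|x|$, we have
\[
-2-2\epsilon\leq t\zeta'/\zeta\leq1,\qquad \tr T=2\tr\mu,\qquad-\tr\mu\leq T(\nu,\nu)\leq(1-2\epsilon)\tr\mu .
\]
Therefore
\[
0=\int\zeta\tr T+|x|\zeta'\,T(\nu,\nu)\geq2\epsilon\int\zeta\tr\mu ,
\]
and $\mu=0$. Now $h$ is harmonic, and its growth forces $h=h_0+h_1|x|^{-2}$ with constant matrices $h_0,h_1$. The second equation in (\ref{linear}) gives $h_1=\frac12(\tr h_1)I$, so $h_1=0$. Then $h$ is constant, a contradiction. This proves (\ref{annuli}).

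\textbf{Step (3)}. Choose $C_0$ with $a_k\leq C_02^{-5k/2}$ for $k_0-J\leq k<k_0$. For $\theta>0$, put $b_k=C_02^{-5k/2}+\theta2^{\epsilon k}$. Then $b_{k+j}\leq\beta_jb_k$ and $a_k/b_k\to0$. If the maximum of $a_k/b_k$ over $k\geq k_0-J$ exceeded $1$, it would be attained at some $k\geq k_0$, contrary to (\ref{annuli}). Letting $\theta\to0$, we obtain $a_k\leq C_02^{-5k/2}$.

Hence $G$ converges at infinity at the rate $\rho^{-5/2}$. We normalize its limit to be $I$, and then $\Gamma$ acts on $u$ by orthogonal matrices. By Step (1), $|u|/\rho\to1$ and $u$ is an embedding on each far annulus $\{\frac r2\leq\rho\leq2r\}$. So $u$ is proper and injective near infinity, and it is an equivariant diffeomorphism between neighborhoods of infinity. The integral bounds in (\ref{ALE}) follow from Proposition \ref{prop holder} by scaling.
\end{proof}

\subsection{The pinching conjecture in dimension four}

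We say that a spin structure on $M$ is \textbf{standard at infinity} if the induced spin structure on the flat manifold $\{|x|>r_0\}/\Gamma$ has a nonzero parallel spinor.

\begin{theorem}\label{thm four}
Let $(M^4,g)$ be complete with $Rc\geq\epsilon Rg\geq0$ for some $\epsilon>0$, and assume $\AVR>0$. Then $M$ is asymptotically locally Euclidean in the sense of (\ref{ALE}). Moreover:
\begin{enumerate}
\item[(a)] If $\AVR>\frac12$, or if $M$ is simply connected at infinity, then $M$ is isometric to $\R^4$.
\item[(b)] If $M$ has a spin structure which is standard at infinity, then $M$ is hyperk\"ahler, and in particular Ricci-flat. This applies whenever $M$ is spin and $\AVR>\frac14$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\AVR=1$, then $M=\R^4$. Otherwise Proposition \ref{prop ALE} applies, and the end has fundamental group $\Gamma$ of order $\AVR^{-1}\geq2$. This proves the first claim and (a).

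\textbf{Step (1)}. Assume that the spin structure is standard at infinity. Using the equivariant orthonormal frame $(G^{1/2})^{ij}\partial_j$, we transplant a unit parallel spinor to the end, and we extend it to a smooth spinor $\psi_0$ on $M$. Near infinity, $|\psi_0|=1$ and $|\nabla\psi_0|\leq C|\partial g|$. Put
\[
Q(\psi)=\int_M|\nabla\psi|^2+\tfrac14R|\psi|^2 .
\]
By (\ref{ALE}), $Q(\psi_0)<\infty$.

Let $\mathcal D$ be the Dirac operator. The Lichnerowicz formula writes $|\nabla\psi|^2+\frac14R|\psi|^2-|\mathcal D\psi|^2$ as the divergence of a field bounded by $C|\psi||\nabla\psi|$. By (\ref{ALE}) and the H\"older inequality,
\[
r^{-1}\int_{r\leq|x|\leq2r}|\nabla\psi_0|\leq Cr^{-\frac12}\to0 .
\]
So a cut-off argument gives
\begin{equation}\label{Witten}
Q(\psi_0+\xi)=\int_M|\mathcal D(\psi_0+\xi)|^2
\end{equation}
for every compactly supported smooth $\xi$. This extends to the completion $\mathcal H$ of such spinors in the norm $Q(\xi)^{1/2}=\|\mathcal D\xi\|_{L^2}$. Since $Rc\geq0$ and $\AVR>0$, the Sobolev inequality gives $\mathcal H\subset L^4$.

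Let $\psi=\psi_0+\xi$ minimize (\ref{Witten}) over $\xi\in\mathcal H$. Then $\mathcal D\psi$ is an $L^2$ harmonic spinor. It is parallel because $R\geq0$, and so it vanishes because the volume is infinite. Hence $Q(\psi)=0$. Also $\psi\neq0$, since $\psi_0\notin L^4$. Thus $M$ has a nonzero parallel spinor, and its holonomy is contained in $SU(2)$.

\textbf{Step (2)}. If $\frac14<\AVR<1$, then $|\Gamma|$ is $2$ or $3$. Spin structures on the end correspond to lifts of $\Gamma$ to $SU(2)\times SU(2)$. For $\Gamma=\{\pm I\}$, the lifts of $-I$ are $(1,-1)$ and $(-1,1)$, and each of them fixes a half-spin space. A group of order $3$ acting freely is conjugate in $O(4)$ to a subgroup of $SU(2)$. Its lift is unique and fixes a half-spin space. So in both cases every spin structure is standard at infinity, and (b) follows.
\end{proof}

\end{document}
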